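# Longest increasing subsequences of random walks: the limit law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_n$ be the length of the longest increasing subsequence of a centred random walk with $n$ steps. For steps of finite variance, Angel, Balka and Peres showed that $\mathbb E L_n=n^{1/2+o(1)}$. Simulations have since suggested that $L_n/\mathbb E L_n$ has a universal limit law, and a Gumbel law has been proposed for it. We prove convergence and universality for every centred step distribution in the domain of attraction of the normal law. The limit is not Gumbel: it is the law of $\sqrt{2/\pi}\,\max_{[0,1]}|B|$, where $B$ is a Brownian motion. The proof rests on the gaps sequence of iterated two-sided geometric random walks.

## 1 Introduction

Let $X_1,X_2,\dots$ be i.i.d. centred, non-degenerate real random variables, and let $S_0=0$ and $S_k=X_1+\dots+X_k$. A *chain* is a sequence of indices $i_1<\dots<i_k$ such that $S_{i_1}\le\dots\le S_{i_k}$. Denote by $L_n$ the largest number of terms of a chain contained in $[0,n]$. The following proposition collects bounds from Angel, Balka and Peres [2].

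**Proposition 1.1.** *Assume that $X_1$ has finite variance.*

(1) *There is $c>0$ such that, for every $\varepsilon>0$ and $n$ large, $c\sqrt n\le \mathbb E L_n\le n^{1/2+\varepsilon}$.*

(2) *For the simple random walk, $\mathbb E L_n\ge c\sqrt n\log n$.*

Pemantle and Peres [14] showed that the exponent $1/2$ fails for very heavy tails. The limit distribution of $L_n$ has been studied numerically. Mendonça [11] observed that the rescaled histograms collapse on a single curve, apparently the same for all steps of finite variance. Börjes, Schawe and Hartmann [3] tested this far into the tails. Mendonça, Schawe and Hartmann [13] state the prediction that $L_n/\mathbb E L_n$ has a universal limit density, note that this density is unknown, and put forward the Gumbel law as a candidate. See [12] for more recent simulations. To our knowledge, convergence in law has not been proved for any step distribution.

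We settle this question. We show that
$$\frac{L_n}{\mathbb E L_n}\ \xrightarrow[n\to\infty]{(d)}\ \sqrt{\frac2\pi}\ \max_{0\le t\le1}|B_t| .$$
The reason is that, to first order, the length of the longest chain between two times is proportional to the height gained by the walk between them. No regularity of the steps is needed, and the order of magnitude of $\mathbb E L_n$ is never used.

One ingredient parallels an idea of Casse and Marckert [5]. When independent two-sided processes with stationary independent increments are composed, the gaps between the images of several points form an autonomous Markov chain. For Brownian motion, this chain acts on products of exponential laws through their parameters. We use analogous properties of two-sided random walks with geometric increments. Their iterates encode the up-steps of a simple random walk, by the classical correspondence with branching processes [7, 9].

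The paper is organised as follows. Section 2 introduces the processes. Section 3 describes the gaps chain and the encoding. In Section 4 a non-negative control is added at each iteration. We bound the total control that the iteration can absorb, and we construct controls of the same order. Both multiscale arguments adapt ideas from the Leighton–Shor matching theorem [10, 15].

Section 5 contains the main result, Theorem 5.1. We take the best constant in a linear lower bound for chain lengths, and show that it could be improved unless it also gave an upper bound. This scheme is borrowed from Gwynne and Miller's proof of the uniqueness of the Liouville quantum gravity metric [6]. Section 6 lists some remaining questions.

## 2 Random processes

**The walk.** We assume throughout that there are numbers $s_n>0$ such that
$$S_n/s_n\xrightarrow[n\to\infty]{(d)}\mathcal N(0,1).\tag{H}$$
For steps of finite variance $\sigma^2$, take $s_n=\sigma\sqrt n$. Write $\widehat S_k=S_k/s_n$, leaving the dependence on $n$ implicit.

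Under (H), the process $(\widehat S_{\lfloor nt\rfloor},t\ge0)$ converges in law, locally uniformly, to a standard Brownian motion $B$ [8, Chapter 16]. In particular, for fixed $\tau$, the largest step of $\widehat S$ before time $\tau n$ tends to $0$ in probability. Being centred, $S$ is recurrent.

**Its skeleton.** Fix $r>0$. Set $\theta_0=0$, $Y_0=0$, and
$$\theta_{j+1}=\min\{k>\theta_j:|\widehat S_k-rY_j|\ge r\},\qquad Y_{j+1}=Y_j+\operatorname{sign}(\widehat S_{\theta_{j+1}}-rY_j).$$
We call $Y$ the *skeleton at scale $r$*. As long as no step of $\widehat S$ has exceeded $r$ in absolute value,
$$|\widehat S_k-rY_j|<r\qquad\text{for }\theta_j\le k<\theta_{j+1}.\tag{1}$$

Exit times from intervals are almost surely continuous functionals of Brownian motion. Hence, for fixed $r$ and $j$, as $n\to\infty$:

- $(Y_0,\dots,Y_j)$ converges in law to a simple random walk;
- $\theta_j/n$ is tight;
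- $\widehat S_{\theta_j}-rY_j\to0$ in probability.

The same holds if $\widehat S$ starts from $o(1)$ instead of $0$.

**Remark 2.1.** Consider an event determined by $Y$ up to a stopping time that is almost surely finite for the simple random walk. By the above, its probability converges to its value for the simple random walk. By the strong Markov property, this also applies to the skeleton restarted at such a stopping time $T$: conditional probabilities given the past of $S$ at time $\theta_T$ converge in probability.

**The geometric walk.** Let $F:\mathbb Z\to\mathbb Z$ be the two-sided random walk with $F(0)=0$ and i.i.d. increments
$$\mathbb P\big(F(z)-F(z-1)=j\big)=2^{-j-1},\qquad j\ge0 .$$
It is non-decreasing, and $\mathbb EF(z)=z$. Let $F_0,F_1,\dots$ be independent copies of $F$, and let $\mathcal F_x=\sigma(F_y,\,y<x)$. We write $\mathsf{Geo}[k]$ for the geometric law on $\{1,2,\dots\}$ with mean $k$.

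## 3 Iteration of geometric walks: general properties

**Notation.** A *trajectory* on the integer interval $[p,q]$, with *controls* $b_p,\dots,b_{q-1}\in\mathbb Z$, is a sequence satisfying
$$Z_{x+1}=F_x(Z_x)+b_x,\qquad p\le x<q.$$
With zero controls, $Z_q=F_{q-1}\circ\dots\circ F_p(Z_p)$.

A trajectory is *admissible* if its controls are non-negative. It is a *line of slope $u$* if they all equal $u$. The constant sequence $0$ is a line, called the *null line*. Since the $F_x$ are monotone, raising the slope of a line by $1$ raises its endpoint by at least $1$. Lines are discrete counterparts of squared Bessel flow lines, for which see [1].

We write $f\lesssim g$ if $f\le Cg$ for an absolute constant $C$.

### 3.1 Evolution of the gaps

**Proposition 3.1.** *Let $Z,Z'$ be trajectories on $[p,q]$ with deterministic controls $b,b'$. Assume that $Z_p$ is $\mathcal F_p$-measurable and that $Z'_p-Z_p$ is deterministic. Then the gap $D=Z'-Z$ satisfies*
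$$D_{x+1}=\widetilde F_x(D_x)+b'_x-b_x,\tag{2}$$
*where the $\widetilde F_x=F_x(Z_x+\cdot)-F_x(Z_x)$ are independent copies of $F$, independent of $\mathcal F_p$. In particular, gaps of this kind taken on intervals with disjoint interiors are independent.*

*Proof.* The point $Z_x$ is $\mathcal F_x$-measurable, while $F_x$ is independent of $\mathcal F_x$ and has stationary increments. So $\widetilde F_x$ is a copy of $F$ that is independent of $\mathcal F_x$ and $\mathcal F_{x+1}$-measurable. ∎

Geometric laws now play the role that exponential laws play in [5].

**Lemma 3.2.** (1) *Consider lines of slopes $u,u+1,\dots,u+w$ issued from one point. After $k\ge1$ steps, their gaps sequence consists of $w$ independent $\mathsf{Geo}[k]$ variables.*

(2) *Let $w\ge0$, and run $k$ steps of (2) with $b'_x-b_x=-w$. The final gap is non-positive if and only if the initial gap is at most $A_k$, where $A_k$ depends only on the $\widetilde F_x$. The variable $A_k+w+1$ is distributed as a sum of $w+1$ independent $\mathsf{Geo}[k+1]$ variables.*

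*Proof.* (1) Distinct gaps use disjoint sets of increments of $F_x$, so they evolve independently, each by $D\mapsto F(D)+1$. The generating function of $\mathsf{Geo}[k]$ is $f_k(s)=s/(k-(k-1)s)$. We have $f_1(s)=s$ and
$$s\,f_k\big(1/(2-s)\big)=f_{k+1}(s).$$
Thus one iteration changes the parameter $k$ into $k+1$.

(2) Work backwards from the last step. By monotonicity, $A_0=0$ and $A_{j+1}=\max\{z:F(z)\le A_j+w\}$, with a new independent copy of $F$ each time.

View $F(z)$ as the number of heads before the $z$th tail in fair coin tossing. For $y\ge0$, $\max\{z:F(z)\le y\}$ is the number of tails before the $(y+1)$th head, so it has the law of $F(y+1)$. Therefore $A_j+w+1$ starts from $w+1$ and evolves in law by $D\mapsto F(D)+w+1$. Now apply (1). ∎

**Lemma 3.3.** *In the setting of Proposition 3.1, let $\ell=q-p$ and $a>0$. Assume that $|\mathbb ED_x|\le a\ell$ for all $x$. Then $M=D_q-\mathbb ED_q$ satisfies, for $t>0$,*
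$$\mathbb P(|M|\ge t\ell)\le2\exp\Big(-\frac{t^2}{12(a+t)}\Big).\tag{3}$$
*Consequently there is a function $\zeta\ge0$ of $M$ with $\mathbb Ee^{\zeta}\le3$ and $|M|\lesssim\ell(\sqrt{a\zeta}+\zeta)$.*

*Proof.* The function $\log\mathbb Ee^{s(F(1)-1)}=-s-\log(2-e^s)$ has second derivative at most $6$ for $|s|\le1/4$. In this range, $\mathbb Ee^{s(F(z)-z)}\le e^{3s^2|z|}$. So, with $M_x=D_x-\mathbb ED_x$, the processes
$$\exp\Big(\pm sM_x-3s^2\sum_{p\le y<x}|D_y|\Big)$$
are supermartingales.

Stop them when $|M_x|\ge t\ell$. Before that time, $|D_y|\le(a+t)\ell$. The probability in (3) is thus at most $2\exp(-st\ell+3s^2(a+t)\ell^2)$. Choose $s=t/(6(a+t)\ell)$.

For the last claim, take $\zeta=t^2/(24(a+t))$ with $t=|M|/\ell$, so that $\mathbb P(\zeta\ge y)\le2e^{-2y}$. ∎

### 3.2 Encoding of the simple random walk

Here $Y$ is a simple random walk from $0$, and $H_x$ is its hitting time of $x$. A *staircase* is a sequence of up-steps of $Y$, in chronological order, whose starting levels are non-decreasing.

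For $x,z\ge0$, let $F_x(z)$ be the number of up-steps from $x$ made before the $z$th down-step from $x$, with $F_x(0)=0$. The steps taken from the various levels form independent sequences of fair coin tosses. After an independent extension to $z<0$, the $F_x$ are therefore independent copies of $F$.

To non-negative controls $b$ we associate times $T_x=T_x(b)$. Set $T_0=0$, and let $T_{x+1}$ be the time at which the $(b_x+1)$th up-step from $x$ after $T_x$ is completed. For deterministic $b$, these are finite stopping times.

**Lemma 3.4.** (1) *Let $Z$ be the trajectory with $Z_0=0$ and controls $b$. For $x\ge1$, $T_x$ is the time of the $(Z_x+1)$th arrival at $x$ from $x-1$. Thus $T_x$ is an increasing function of $Z_x$, and $T_x=H_x$ if and only if $Z_x=0$.*

(2) *A staircase with starting levels in $[0,R)$, completed by time $H_R$, has at most $R+\sum_xb_x$ steps, where $b$ is the control sequence of some admissible trajectory with $Z_0=Z_R=0$.*

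*Proof.* (1) Suppose that $Z_x$ down-steps from $x$ precede $T_x$, as is the case for $x=0$. The last step from $x$ before $T_x$, if there is one, goes down. So $F_x(Z_x)$ up-steps from $x$ precede $T_x$.

By time $T_{x+1}$ there have been $F_x(Z_x)+b_x+1=Z_{x+1}+1$ up-steps from $x$. Hence there have been $Z_{x+1}$ down-steps from $x+1$, and the induction continues.

(2) Let $T_{x+1}$ be the end of the last step from $x$ in the staircase. If there is none, let it be the first visit to $x+1$ after $T_x$. Since $Y$ skips no level, induction shows that $T_x\le H_R$, and that the steps of the staircase from levels at least $x$ begin at or after $T_x$.

These times come from non-negative controls $b$, and the staircase has at most $b_x+1$ steps from $x$. Finally $T_R=H_R$, so $Z_R=0$. ∎

## 4 Controlled iterations

Over $R$ iterations, the relevant size of the controls is $(\log R)^{3/2}$. What matters for Section 5 is that the same size occurs in the upper bound and in the construction.

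### 4.1 A bound on the total control

We use Burkholder's weak type inequality [4]: martingale differences $d_1,\dots,d_m$ satisfy
$$\mathbb P\Big(\big(\textstyle\sum_k d_k^2\big)^{1/2}>t\Big)\le\frac3t\,\mathbb E\Big|\sum_kd_k\Big| .$$
Hölder's inequality gives $\sum_k|d_k|^{3/4}\le m^{5/8}(\sum_kd_k^2)^{3/8}$. Integrating the tail, we obtain
$$\sum_{k=1}^m\mathbb E|d_k|^{3/4}\lesssim m^{5/8}\Big(\mathbb E\Big|\sum_kd_k\Big|\Big)^{3/4}.\tag{4}$$

**Proposition 4.1.** *There is a constant $C_1$ such that, with probability tending to $1$ as $m\to\infty$, every admissible trajectory on $[0,2^m]$ with $Z_0=Z_{2^m}=0$ satisfies*
$$\sum_xb_x\le C_12^mm^{3/2}.$$

*Proof.* We approximate the trajectory by a line on each dyadic interval. An interval $J=[p,q]$ of depth $k$ has length $|J|=2^{m-k}$. Sums over $x\in J$ run over $p\le x<q$.

**1. A family of lines.** The root $[0,2^m]$ carries the null line. Give every other dyadic interval $J=[p,q]$ a label $(\alpha_J,\beta_J)\in\mathbb Z^2$, and put $t_J=1+|\alpha_J|+|\beta_J|$. If the parent $I$ of $J$ carries the line $P^I$ of slope $u_I$, then $J$ carries the line $P^J$ defined by
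$$P^J_p=P^I_p+\alpha_Jm|J|,\qquad u_J=u_I+\beta_Jm .$$

Fix the labels and consider two gaps on $J$. The first is $P^J-P^I$. The second is the gap between $P^J$ and the line of slope $u_J+m$ with the same starting point. Let $M_J$ and $M_J^+$ be their centred final values.

Lemma 3.3 applies with $a=mt_J$ and $a=m$ respectively. Let $\zeta_J$ be the larger of the two variables it provides. Then $\mathbb Ee^{\zeta_J}\le6$ and
$$|M_J|\lesssim|J|\big(\sqrt{mt_J\zeta_J}+\zeta_J\big),\qquad|M_J^+|\lesssim|J|(m+\zeta_J).\tag{5}$$
The only labels involved in $\zeta_J$ are those of $J$ and its ancestors. By Proposition 3.1, the $\zeta_J$ of a given depth are independent. At the root we set $\zeta=0$.

**2. A union bound.** Put $h_J=C_0+4\log t_J$. For a non-empty set $\mathcal S$ of intervals of one depth $k\ge1$, let $\mathcal A$ consist of the members of $\mathcal S$ and their ancestors other than the root. Let $\mathcal E$ be the event that, for all $\mathcal S$ and all labels,
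$$\sum_{J\in\mathcal S}\zeta_J\le\sqrt m+\sum_{J\in\mathcal A}h_J.\tag{6}$$

For fixed $\mathcal S$ and fixed labels on $\mathcal A$, (6) fails with probability at most $e^{-\sqrt m}\prod_{J\in\mathcal A}6e^{-h_J}$. The set $\mathcal A$ determines $\mathcal S$, and there are at most $4^{j+1}$ sets $\mathcal A$ of size $j$. Choose $C_0$ such that
$$6e^{-C_0}\sum_{\alpha,\beta\in\mathbb Z}(1+|\alpha|+|\beta|)^{-4}\le\tfrac1{20}.$$
Then $\mathbb P(\mathcal E^c)\le e^{-\sqrt m}$. The rest of the proof is deterministic and takes place on $\mathcal E$.

**3. The labels of a trajectory.** Let $Z$ be as in the statement. Choose the labels from the root downwards. First take $\alpha_J$ such that $0\le Z_p-P_p^J<m|J|$. Then take the largest $\beta_J$ such that $P^J_q\le Z_q$. By maximality and (5),
$$0\le Z_q-P_q^J\lesssim|J|(m+\zeta_J).\tag{7}$$
These bounds also hold at the root.

With $W_x(z)=F_x(z)-z$, define the corrected slope
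$$v_J=\frac1{|J|}\Big(Z_q-Z_p-\sum_{x\in J}W_x(P^J_x)\Big)=u_J+\frac{(Z_q-P^J_q)-(Z_p-P^J_p)}{|J|}.$$
It vanishes at the root, and $|v_J-u_J|\lesssim m+\zeta_J$. For a leaf $J=[x,x+1]$, the monotonicity of $F_x$ gives
$$0\le b_x\le v_J+m.\tag{8}$$

Let $I$ have left child $J$ and right child $J'$. Since $M_J=\sum_{x\in J}\big(W_x(P^J_x)-W_x(P_x^I)\big)$, we have
$$\Delta_I:=\frac{v_J+v_{J'}}2-v_I=-\frac{M_J+M_{J'}}{|I|}.\tag{9}$$

To bound the labels of $J$ and $J'$, write
$$d=\tfrac12|v_J-v_{J'}|,\qquad t=t_J+t_{J'},\qquad\zeta=\zeta_I+\zeta_J+\zeta_{J'},\qquad\mu=\frac{|M_J|+|M_{J'}|}{|J|}.$$
By (9), both $m|\beta_J|$ and $m|\beta_{J'}|$ are $\lesssim d+\mu+m+\zeta$. Also $\alpha_J\in\{0,1\}$. At the midpoint of $I$, write $Z-P^I=(Z-P^J)+(P^J-P^I)$ and use (7). This gives
$$m|\alpha_{J'}|\lesssim m+\zeta+m|\beta_J|+\mu .$$
Finally $\mu\lesssim\sqrt{mt\zeta}+\zeta$ by (5). Adding these bounds and absorbing the square root yields
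$$mt\lesssim m+d+\zeta.\tag{10}$$

**4. Moments of the errors.** Let $\langle\cdot\rangle$ denote the average over $x\in\{0,\dots,2^m-1\}$. Let $t_k,h_k,\zeta_k,v_k$ be the functions of $x$ given by the interval of depth $k$ containing $[x,x+1]$. Put
$$\Theta=\sum_{k=1}^m\langle t_k^{3/4}\rangle\in[m,\infty).$$

Apply (6) to the set of intervals of depth $k$ with $\zeta_J>y$. Let $\sigma$ be their proportion, and assume $\sigma>0$, so that $\sigma\ge2^{-k}$. They have at most $\sigma2^k$ ancestors at each depth. By Cauchy–Schwarz,
$$y\sigma\le\sigma^{1/2}\eta_k,\qquad\text{where}\quad\eta_k=2^{-k/2}\sqrt m+\sum_{j=1}^k2^{(j-k)/2}\langle h_j^2\rangle^{1/2}.$$
Thus $\sigma\le\eta_k^2/y^2$, and integration gives $\langle\zeta_k^{3/2}\rangle\le1+3\eta_k^2$. Since $h_j^2\lesssim t_j^{3/4}$, summing over $k$ gives
$$\sum_{k=1}^m\langle\zeta_k^{3/2}\rangle\lesssim\Theta.\tag{11}$$

**5. Closing the estimates.** Let $\Delta_k$ be the function of $x$ given by (9) for the interval $I$ of depth $k-1$, and let $\Gamma=\sum_k\langle|\Delta_k|\rangle$. From (5), (9), (11) and $\sqrt{t\zeta}\le t^{3/4}+\zeta^{3/2}$,
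$$\Gamma\lesssim\sqrt m\,\Theta.\tag{12}$$

The functions $d_k=v_k-v_{k-1}-\Delta_k$ are dyadic martingale differences for $\langle\cdot\rangle$. Hence $\langle v_m\rangle\le\Gamma$, and (8) gives
$$\langle b\rangle\le\Gamma+m,\qquad\langle|v_m|\rangle\le\Gamma+2m.\tag{13}$$
It follows that $\langle|\sum_kd_k|\rangle\le2\Gamma+2m\lesssim\sqrt m\,\Theta$.

The number $d$ in (10) is $|d_k|$. So (10), (4) and (11) imply
$$\Theta\lesssim m+m^{-3/4}m^{5/8}(\sqrt m\,\Theta)^{3/4}+m^{-3/4}\Theta=m+m^{1/4}\Theta^{3/4}+m^{-3/4}\Theta .$$
For large $m$, this forces $\Theta\lesssim m$. By (12) and (13), $\langle b\rangle\lesssim m^{3/2}$. ∎

**Corollary 4.2.** *Let $R\to\infty$ along powers of $2$. With probability tending to $1$, every staircase of the simple random walk with starting levels in $[-R/2,R/2)$, completed by time $H_{R/2}$, has at most $(C_1+1)R(\log_2R)^{3/2}$ steps.*

*Proof.* Apply Lemma 3.4(2) and Proposition 4.1 to a simple random walk, and retain its portion between $H_{R/2}$ and $H_R$. ∎

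### 4.2 Trajectories with large controls

Consider a line of slope $u\ge1$ on an interval $[p,p+2k]$, with an $\mathcal F_p$-measurable starting point. Let $g=\lfloor u^{1/3}\rfloor$. To *bend* the line is to replace it by the trajectory with the same starting point and with controls
$$u^+=u+g+g^2\ \text{ on the first half},\qquad u^-=u+g-g^2\ \text{ on the second half}.$$
The bend is *free* if the new trajectory ends at or below the endpoint of the line.

**Lemma 4.3.** *There is an integer $u_*$ such that, for all $u\ge u_*$ and $k\ge1$, the bend is free with probability at least $p_0=1/100$. Moreover $u/2\le u^\pm\le2u$, and*
$$\frac12\Big(\frac1{u^+}+\frac1{u^-}\Big)\le\frac1u,\qquad\frac{(u^+)^{2/3}+(u^-)^{2/3}}2\ge u^{2/3}+\frac12.\tag{14}$$

*Proof.* By Lemma 3.2, the gap $D$ at the midpoint is a sum of $g^2+g$ independent $\mathsf{Geo}[k]$ variables. The bend is free exactly when $D\le A$, where $A$ is independent of $D$ and is a sum of $g^2-g+1$ independent variables of law $\mathsf{Geo}[k+1]-1$.

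The variable $A-D$ has mean $-(2g-1)k$ and variance at least $(g^2-g)k^2$. Each summand has third absolute central moment $\lesssim k^3$. By the Berry–Esseen theorem, as $g\to\infty$ and uniformly in $k$,
$$\mathbb P(A\ge D)\ge\mathbb P(\mathcal N(0,1)\ge2)-o(1).$$
This exceeds $p_0$ for large $u$.

The first inequality in (14) is equivalent to $g^3\le u+g$. By Taylor's formula, the left side of the second is $u^{2/3}+\frac23-\frac19+o(1)$. ∎

Put $u_0=4u_*$, and fix an even integer $K$ with $(\log2)/(K-1)\le p_0/64$. Fix $c_0>0$ with $(2c_0)^{2/3}<p_0/48$.

Given integers $d,\ell\ge1$, let $R=K^d\ell$ and $\lambda=c_0d^{3/2}$. Divide $[0,R]$ into $K$ equal parts, and repeat down to depth $d$. The leaves have length $\ell$.

The root carries the line of slope $u_0$ issued from $0$. An interval is *active* if the slope of its line lies in $[u_*,\lambda)$. At each active interval of depth less than $d$, we may choose to bend the line. Whether or not a bend is made, the children carry the restrictions of the resulting trajectory. These are lines because $K$ is even.

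Once the choices at the ancestors of an interval are fixed, its slope is deterministic. Its line is then the final portion of a trajectory issued from $Z_0=0$ with deterministic non-negative controls.

**Proposition 4.4.** *Bend at an active interval exactly when the bend is free. With probability tending to $1$ as $d\to\infty$, uniformly in $\ell$, at least half of the leaves have slope at least $\lambda$.*

*Proof.* Fix a depth $j<d$ and arbitrary choices at all smaller depths. There are at most $2^{K^j/(K-1)}$ possibilities. By Proposition 3.1, the bends at the active intervals of depth $j$ are free independently of each other.

If at least $K^j/4$ intervals are active, Chernoff's bound shows that at least $p_0K^j/8$ of their bends are free, except with probability $e^{-p_0K^j/32}$. Hence this implication holds for all choices and all $j\in[d/2,d)$, outside an event of probability at most $\sum_{j\ge d/2}e^{-p_0K^j/64}$. We exclude that event.

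Now make the choices of the statement. Let $U_j$ be the slope at depth $j$, as a function of the position, and let $\langle\cdot\rangle$ be the average over positions. By (14), $\langle1/U_j\rangle\le1/u_0$. So at most a quarter of the intervals at any depth have slope below $u_*$.

Suppose that fewer than half of the leaves have slope at least $\lambda$. Slopes no longer change once inactive, so at every depth at least a quarter of the intervals are active. By (14), $\langle U_j^{2/3}\rangle$ never decreases, and it increases by at least $p_0/16$ at each $j\in[d/2,d)$. For large $d$, this gives $\langle U_d^{2/3}\rangle\ge p_0d/48$. But $U_d\le2\lambda$, which contradicts the choice of $c_0$. ∎

We shall need controls equal to an arbitrary multiple of $d^{3/2}$, on a positive proportion of the levels.

A *block* consists of a leaf $[p,p+\ell]$ and deterministic non-negative controls $b_0,\dots,b_{p+\ell-1}$. Its *window* is the time interval $[T_p(b),T_{p+\ell}(b)]$. Blocks with distinct leaves are *ordered* if their windows have disjoint interiors and occur in the same order as their leaves.

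**Corollary 4.5.** *For every $M'\ge1$ there is an integer $G\ge5$ with the following property. For all large $d$ and all positive multiples $\ell$ of $G$, there is a deterministic family of at most $(2K)^d$ blocks such that:*

(1) *in each block, $b_x\ge M'd^{3/2}$ at the $\ell/G$ levels $x\in[p,p+\ell)$ with $x\equiv-1\pmod G$, called its heavy levels;*

(2) *with probability at least $p_1=e^{-u_0}/2$, the family contains $K^d/2$ ordered blocks whose windows end by time $H_{2R}$.*

*Proof.* Let $N'=\lceil M'd^{3/2}\rceil$. Take $G\ge5$, independent of $d$, such that $N'/G\le\lambda/2$.

Consider every leaf, together with every set of choices at its ancestors that gives it a slope $u\ge\lambda$. There are at most $(2K)^d$ such pairs. For each of them, replace the controls on the leaf by $N'$ at the heavy levels and by $0$ elsewhere. This defines the family.

The gap between the line of the leaf and the new trajectory has mean in $[0,u\ell]$, and its final mean is at least $u\ell/2$. By (3), it ends below $0$ with probability at most $2e^{-\lambda/72}$. Since $(2K)^de^{-\lambda/72}\to0$, with probability tending to $1$ every block ends at or below its line.

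For the choices of Proposition 4.4, only free bends are made. So each leaf line ends at or below the starting point of the next one, and the last ends at or below the endpoint $Z_R$ of the root line. By Lemma 3.4(1), the corresponding blocks are ordered, and their windows end by the time $T_R$ of the root line.

Finally, $T_R\le H_{2R}$ if the line of slope $0$ issued from $Z_R$ is at $0$ after $R$ steps. Compare it with the null line, using Lemma 3.2(2) with $w=0$. By Jensen's inequality, this has probability
$$\mathbb E\Big[\Big(\frac R{R+1}\Big)^{Z_R}\Big]\ge e^{-\mathbb EZ_R/R}=e^{-u_0}.\qquad∎$$

## 5 Increasing subsequences of random walks

### 5.1 Main results

For $i\le j$, let $L(i,j)$ be the largest value of $k-1$ over chains $i=i_1<\dots<i_k=j$. Set $L(i,j)=0$ if there is no such chain. Then $L_n=1+\max_{i\le j\le n}L(i,j)$, and
$$L(i,k)\ge L(i,j)+L(j,k)\qquad\text{if }i\le j\le k\text{ and }S_i\le S_j\le S_k.\tag{15}$$
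Let $\rho_n=\max_{0\le i\le j\le n}(S_j-S_i)$ be the largest rise of the walk.

**Theorem 5.1.** *Assume* (H). *For every $\tau>0$,*
$$\max_{0\le i\le j\le\tau n}\left|\frac{L(i,j)}{\mathbb EL_n}-\sqrt{\frac2\pi}\,\frac{(S_j-S_i)^+}{s_n}\right|\ \xrightarrow[n\to\infty]{}\ 0\qquad\text{in probability.}\tag{16}$$
*In particular:*

1. *$L_n/\mathbb EL_n$ converges in law, with all moments, to $\sqrt{2/\pi}\,\max_{[0,1]}|B|$. The limit has density*
$$\mathsf g(z)=\frac2{z^3}\sum_{k\ge0}(-1)^k(2k+1)\exp\Big(-\frac{(2k+1)^2\pi}{4z^2}\Big),\qquad z>0 .$$
2. *For every $t>0$, $\ \mathbb EL_{\lfloor tn\rfloor}/\mathbb EL_n\to\sqrt t$.*
3. *Uniformly over all longest chains $i_1<\dots<i_{L_n}$ in $[0,n]$,*
$$\max_k\left|\frac{S_{i_k}-S_{i_1}}{\rho_n}-\frac k{L_n}\right|\to0\qquad\text{in probability.}$$

**Remark 5.2.** The limit lives on $(0,\infty)$ and has a Gaussian upper tail, so it is not a Gumbel law. Its variance is $4\mathsf C/\pi-1\approx0.166$, where $\mathsf C$ is Catalan's constant. For Gaussian steps and $n=10^8$, the simulations of [13] give mean $69946$ and variance $8.399\times10^8$. This is a normalised variance of about $0.172$.

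**Remark 5.3.** The proof also applies to strictly increasing subsequences. For the simple random walk their maximal length is exactly $\rho_n+1$, in agreement with the theorem.

### 5.2 The best linear lower bound

Write $a_n=\mathbb EL_n$ and $\widehat L=L/a_n$. Since record times form a chain, $a_n\to\infty$.

Restarting the walk each time a chain of $N$ terms is completed gives, as in [2],
$$\mathbb P(L_n\ge kN)\le\mathbb P(L_n\ge N)^k.$$
With $N=\lceil2a_n\rceil$, this yields $\mathbb P(L_n\ge3ka_n)\le2^{-k}$. Cutting time into pieces of length $n$, we see that
$$\text{for every }\tau,\text{ all moments of }L_{\lfloor\tau n\rfloor}/a_n\text{ are bounded in }n.\tag{17}$$

For $r,y>0$ and an integer $N\ge1$, let $\nu$ be the time at which $\widehat S$ completes its $N$th up-crossing of $[-2r,2r]$. The *test event* $\mathcal T_n(r,N,y)$ is that $[0,\nu]$ contains a chain of $\lceil yra_n\rceil$ terms along which $\widehat S$ stays in $[-r,r]$ and increases by at most $r$ in total.

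Start from any sequence of integers tending to infinity. By diagonal extraction, pass to a subsequence along which
$$\mathsf p(r,N,y)=\lim_n\mathbb P\big(\mathcal T_n(r,N,y)\big)$$
exists for all rational $r,y$ and all $N$. Until the last step of the proof, $n$ runs along this subsequence.

For $h>0$, put
$$k_n(h)=\min\{k:\widehat S_k\ge h\},\qquad V_n(h)=\widehat L(0,k_n(h)).$$
Let $\gamma$ be the supremum of the numbers $c\ge0$ such that
$$\mathbb P\big(V_n(h)\ge ch-\varepsilon\big)\to1\qquad\text{for all }h,\varepsilon>0.\tag{18}$$
Since $k_n(1)/n$ is tight, (17) shows that $V_n(1)$ is tight. So $\gamma$ is finite, and (18) holds for $c=\gamma$. We do not yet know that $\gamma>0$.

**Lemma 5.4.** *For all $\tau,\varepsilon>0$, with probability tending to $1$,*
$$\widehat L(i,j)\ge\gamma(\widehat S_j-\widehat S_i)^+-\varepsilon\qquad\text{for all }i\le j\le\tau n .$$

*Proof.* By the invariance principle, we can choose $\chi\in(0,1)$ such that the following holds with probability at least $1-\varepsilon$ for large $n$. Up to time $(\tau+1)n$, $|\widehat S|$ is bounded by $1/\chi$, and $\widehat S$ oscillates by less than $\varepsilon$ on every time interval of length $\lceil\chi n\rceil$.

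Take $i\le j\le\tau n$ with $\Delta=\widehat S_j-\widehat S_i\ge5\varepsilon$. Let $h$ be the largest multiple of $\varepsilon$ not exceeding $\Delta-4\varepsilon$. Define three times:

- $i_1$ is the first multiple of $\lceil\chi n\rceil$ at or after $i$;
- $i_2$ is the first later time at which $\widehat S\ge\widehat S_{i_1}+\varepsilon$;
- $i_3$ is the first time after $i_2$ at which $\widehat S\ge\widehat S_{i_2}+h$.

Then $i<i_2<i_3<j$ and $S_i<S_{i_2}<S_{i_3}<S_j$. Hence $L(i,j)\ge L(i_2,i_3)$.

The pair $(i_1,h)$ takes a bounded number of values. For each fixed value, $\widehat L(i_2,i_3)$ has the law of $V_n(h)$. By (18), with probability at least $1-\varepsilon-o(1)$, we have $\widehat L(i,j)\ge\gamma(\Delta-5\varepsilon)-\varepsilon$ for all such $i,j$. This bound is trivial when $\Delta<5\varepsilon$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

**Lemma 5.5.** *There are no constants $\kappa,p>0$ such that, for every $h>0$,*
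$$\liminf_n\mathbb P\big(V_n(h)\ge(\gamma+\kappa)h\big)\ge p .$$

*Proof.* Suppose that there are. Fix $h$ and an integer $Q$, and let $h'=h/(Q+1)$. Let the walk make $Q$ successive first passages, each to height $h'$ above its current position.

The overshoots tend to $0$ in probability. So, with probability tending to $1$, these passages end below $h$ and before $k_n(h)$. By (15), $V_n(h)$ then dominates a sum of $Q$ independent copies of $V_n(h')$.

Each copy is at least $\gamma h'-o(1)$ in probability. By Chebyshev's inequality, at least $pQ/2$ of them are at least $(\gamma+\kappa)h'$, except with probability $4/(pQ)+o(1)$. Letting $n\to\infty$ and then $Q\to\infty$ gives (18) for $c=\gamma+\kappa p/2$. This contradicts the definition of $\gamma$. ∎

The next proposition is the central step. It says that a thin strip rarely contains a chain beating the rate $\gamma$, even if it is crossed as often as Section 4 allows. Put $\lambda_m=\lceil m^{3/2}\rceil$.

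**Proposition 5.6.** *For every rational $y>\gamma$ and every integer $M\ge1$,*
$$\mathsf p(2^{-m},M\lambda_m,y)\xrightarrow[m\to\infty]{}0 .$$

*Proof.* Suppose that this quantity is at least $3\delta>0$ for infinitely many $m$. We contradict Lemma 5.5. Write $r=2^{-m}$ and $N=M\lambda_m$.

**1. Choice of constants.** For the simple random walk, the numbers of up-steps from $0$ between successive completed up-crossings of $[-3,3]$ are i.i.d. with finite mean. So there is an integer $C_2$ such that, with probability tending to $1$ as $N\to\infty$, $N$ up-crossings of $[-3,3]$ are completed before the $C_2N$th up-step from $0$.

Set $d=\lfloor m/(2\log_2K)\rfloor$. Choose $M'$ such that $M'd^{3/2}\ge C_2N$ for all large $m$, and let $G$ be given by Corollary 4.5.

Only now fix $h>0$, and put
$$\ell=G\Big\lfloor\frac h{3rGK^d}\Big\rfloor,\qquad R=K^d\ell .$$
Since $K^d\le2^{m/2}$, the length $\ell$ grows exponentially in $m$. Fix a value of $m$ with $\mathsf p(r,N,y)\ge3\delta$, so large that Corollary 4.5 applies, the up-crossing event above has probability at least $1-\delta$, and
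$$\frac h4\le rR\le\frac h3,\qquad(2K)^d\exp\Big(-\frac{\delta^2\ell}{8G}\Big)\le\frac{p_1}2 .$$
From here on only $n$ varies. Let $Y$ be the skeleton at scale $r$, and define the times $T_x$ of the blocks from $Y$.

**2. Tests in one block.** Fix a block of the family and one of its heavy levels $x$. Call $x$ *successful* if $T_{x+1}<\infty$ and:

- $|\widehat S_{\theta_{T_x}}-rx|\le r$;
- the walk restarted at $\theta_{T_x}$ realises $\mathcal T_n(r,N,y)$;
- the $N$ up-crossings in this test are completed by time $\theta_{T_{x+1}}$.

Given the first condition, the third holds if $Y$ makes $N$ up-crossings of $[x-3,x+3]$ between $T_x$ and $T_{x+1}$.

Apply the strong Markov property and Remark 2.1. With probability tending to $1$, the conditional probability of success, given the past at $\theta_{T_x}$, is at least $\delta$. This holds simultaneously for the finitely many blocks and heavy levels.

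Success at $x$ is determined by time $\theta_{T_{x+1}}$. By Azuma's inequality, a given block has at least $\delta\ell/(2G)$ successful levels, except with probability $\exp(-\delta^2\ell/(8G))+o(1)$. So all the blocks of the family do, except with probability $p_1/2+o(1)$.

**3. Concatenation.** By Corollary 4.5 and Remark 2.1, with probability at least $p_1/2-o(1)$ we obtain
$$J\ge\frac{K^d}2\cdot\frac{\delta\ell}{2G}\ge\frac{\delta h}{16Gr}$$
successful levels in ordered blocks whose windows end by $H_{2R}$.

The chain found at level $x$ has its values in $[(x-2)r,(x+2)r]$. Heavy levels are at least $5$ apart and lie in $[4,R)$. These chains therefore follow one another in time and in height, inside $(0,h)$. By (1), with probability tending to $1$, they all precede $k_n(h)$.

Join $0$ to the first chain, each chain to the next, and the last chain to $k_n(h)$. The heights gained along these connections add up to at least $h-Jr$. There are at most $R+1$ connections, and $k_n(h)/n$ is tight. So Lemma 5.4 and (15) give, with an error tending to $0$ in probability,
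$$V_n(h)\ge Jyr+\gamma(h-Jr)-o(1)\ge\Big(\gamma+\frac{(y-\gamma)\delta}{16G}\Big)h-o(1).$$
The constants $\kappa=(y-\gamma)\delta/(32G)$ and $p=p_1/2$ do not depend on $h$. This contradicts Lemma 5.5. ∎

### 5.3 Proof of Theorem 5.1

**1. Parameters for the upper bound.** Fix $\tau>0$, $\eta\in(0,1)$ and a rational $y>\gamma$. Choose $A\ge1$, a power of $2$, such that $\max_{k\le\tau n}|\widehat S_k|<A$ with probability at least $1-\eta$ for large $n$. Set
$$r=2^{-m},\qquad R=2A/r,\qquad J=\lceil\eta/r\rceil,\qquad q=\lceil yra_n\rceil .$$
Note that $R\le2AJ/\eta$. Choose $\delta>0$ and an integer $M$, depending only on $A$ and $\eta$, such that for all large $m$
$$2^{R+2J}\delta^{J/2}\le2^{-J},\qquad\tfrac12JM\lambda_m>(C_1+1)R(\log_2R)^{3/2}.\tag{19}$$

Put $N=M\lambda_m$. Fix $m$ so large that $r\le\eta$, $2^{-J}\le\eta$, the event of Corollary 4.2 has probability at least $1-\eta$, and $\mathsf p(r,N,y)<\delta$. The last requirement can be met by Proposition 5.6.

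Call $[xr,(x+1)r)$ the *strip* $x$. A *group* is a chain of $q$ terms along which $\widehat S$ stays in one strip. We claim that, with probability at least $1-3\eta-o(1)$, no chain in $[0,\tau n]$ contains $J$ groups one after the other.

**2. Proof of the claim.** Fix a word $x_1\le\dots\le x_J$ with letters in $[-R/2,R/2)$. We explore the walk in $J$ rounds.

Round $i$ starts at the first visit to the strip $x_i$ strictly after the end of round $i-1$; round $1$ starts at the first visit to the strip $x_1$. A round ends as soon as one of two things happens:

- a group in the strip $x_i$ has been completed since its start;
- the restarted walk has completed $N$ up-crossings of $[-2r,2r]$.

Call the round *quick* if the first has happened, and *slow* otherwise.

A quick round realises $\mathcal T_n(r,N,y)$ for the restarted walk. So its conditional probability is at most $\delta$ for large $n$. Hence at least half of the rounds are quick with probability at most $2^J\delta^{J/2}$. There are at most $2^{R+J}$ words. By (19), with probability at least $1-\eta$, every word has more than $J/2$ slow rounds.

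Suppose that a chain in $[0,\tau n]$ contains $J$ successive groups, and use their strips as the word. By induction, round $i$ ends no later than the last index of group $i$. All rounds therefore end by time $\tau n$.

By (1), each up-crossing in a slow round $i$ produces an up-step of the skeleton from $x_i$. We obtain a staircase with more than $JN/2$ steps. On the event $\max_{k\le\tau n}|\widehat S_k|<A$, it is completed before $H_{R/2}$. By (19), Corollary 4.2 and Remark 2.1, such a staircase exists with probability at most $\eta+o(1)$. This proves the claim.

**3. The upper bound.** A chain from $i$ to $j$ meets at most $(\widehat S_j-\widehat S_i)/r+2$ strips. In each strip, cut it into groups and a remainder of fewer than $q$ terms. On the event of the claim, for all $i\le j\le\tau n$,
$$\widehat L(i,j)\le\frac q{a_n}\Big(J+\frac{(\widehat S_j-\widehat S_i)^+}r+2\Big)\le(y+o(1))\big((\widehat S_j-\widehat S_i)^++4\eta\big).$$
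Let $\eta\downarrow0$ and $y\downarrow\gamma$, using the tightness of $\max_{k\le\tau n}|\widehat S_k|$. Together with Lemma 5.4, this proves (16) along our subsequence, with $\gamma$ in place of $\sqrt{2/\pi}$.

**4. The value of $\gamma$.** It follows that $L_n/a_n-\gamma\rho_n/s_n\to0$ in probability. By Lévy's theorem, the process $B_t-\min_{s\le t}B_s$ has the law of $|B|$. So $\rho_n/s_n$ converges in law to $B^*=\max_{[0,1]}|B|$.

The law of $B^*$ is classical: $\mathbb EB^*=\sqrt{\pi/2}$, and
$$\mathbb P(B^*\le x)=\frac4\pi\sum_{k\ge0}\frac{(-1)^k}{2k+1}\exp\Big(-\frac{(2k+1)^2\pi^2}{8x^2}\Big).\tag{20}$$
By (17), expectations converge, so $1=\gamma\sqrt{\pi/2}$. Thus $\gamma=\sqrt{2/\pi}$, whatever the subsequence. This proves (16) along the full sequence.

**5. The three consequences.** Statement 1 follows from Step 4, (17) and (20). Similarly, $L_{\lfloor tn\rfloor}/a_n$ converges in law to $\gamma\sqrt t\,B^*$, and (17) gives statement 2.

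For statement 3, every initial segment of a longest chain is a longest chain between its own endpoints. Hence $k-1=L(i_1,i_k)$. Apply (16) to this quantity and to $L_n$, and use that $B^*>0$ almost surely. ∎

## 6 Conclusion

The step distribution entered the proof only through the invariance principle, recurrence and the strong Markov property. All the quantitative estimates concerned the gaps of iterated geometric walks. This is why the step distribution affects the normalisation $\mathbb EL_n$ but not the limit law.

The argument uses subsequences and gives no rate of convergence. It shows that $\mathbb EL_n/\sqrt n$ is slowly varying, but provides no asymptotic equivalent for it. Finally, it says nothing about steps attracted to a stable law of index less than $2$, whose skeleton is no longer a simple random walk. The simulations of [11] suggest that the limit law then depends on the index.

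## References

[1] E. Aïdékon, Y. Hu, Z. Shi. An infinite-dimensional representation of the Ray–Knight theorems. *Sci. China Math.* 67, 2024.

[2] O. Angel, R. Balka, Y. Peres. Increasing subsequences of random walks. *Math. Proc. Cambridge Philos. Soc.* 163, 2017. arXiv:1407.2860.

[3] J. Börjes, H. Schawe, A. K. Hartmann. Large deviations of the length of the longest increasing subsequence of random permutations and random walks. *Phys. Rev. E* 99, 042104, 2019.

[4] D. L. Burkholder. Distribution function inequalities for martingales. *Ann. Probab.* 1, 19–42, 1973.

[5] J. Casse, J.-F. Marckert. Processes iterated *ad libitum*. arXiv:1504.06433, 2015.

[6] E. Gwynne, J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. *Invent. Math.* 223, 2021.

[7] T. E. Harris. First passage and recurrence distributions. *Trans. Amer. Math. Soc.* 73, 1952.

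[8] O. Kallenberg. *Foundations of Modern Probability*, second edition. Springer, 2002.

[9] H. Kesten, M. V. Kozlov, F. Spitzer. A limit law for random walk in a random environment. *Compositio Math.* 30, 1975.

[10] T. Leighton, P. Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. *Combinatorica* 9, 1989.

[11] J. R. G. Mendonça. Empirical scaling of the length of the longest increasing subsequences of random walks. *J. Phys. A* 50, 08LT02, 2017.

[12] J. R. G. Mendonça, M. V. Freire. Longest weakly increasing subsequences of discrete random walks on the integers with heavy tailed distribution of increments. arXiv:2603.29047, 2026.

[13] J. R. G. Mendonça, H. Schawe, A. K. Hartmann. Asymptotic behavior of the length of the longest increasing subsequences of random walks. *Phys. Rev. E* 101, 032102, 2020.

[14] R. Pemantle, Y. Peres. Non-universality for longest increasing subsequence of a random walk. *ALEA* 14, 327–336, 2017.

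[15] M. Talagrand. *Upper and Lower Bounds for Stochastic Processes*. Springer, 2014.
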